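\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem*{assumption}{The MSL assumption}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\tp}{\mathsf{T}}

\title{Pseudorandom Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Small Boolean circuits are believed to compute functions that look random. Aaronson and Drucker asked in 2008 whether small arithmetic circuits can likewise compute polynomials that look like random polynomials \emph{of the same degree}. Candidates have been proposed, but as far as we know, none has been reduced to an independently studied hardness assumption.

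Our main result gives such a reduction, from the decisional MinRank Support Learning problem of rank-metric cryptography. For any number of variables and any degree, we sample a polynomial-size arithmetic circuit whose output no polynomial-size adversary with oracle access can distinguish from a uniformly random polynomial of that degree. For every constant degree we prove more: a random algebraic branching program of width $n^{1+\epsilon}$, with suitably chosen layer sizes, looks random even when all of its coefficients are revealed.

The proof shows that a test that recognizes narrow branching programs must also recognize slightly wider ones, and so eventually programs that are truly random. An unconditional argument then passes from constant degree to arbitrary degree.

As consequences, under the same assumption, we obtain a natural proofs barrier in constant degree, the hardness of black-box reconstruction, and a stateless pseudorandom function that supports parity queries over subcubes. The last answers the computational form of a question of Goldreich, Goldwasser and Nussboim.
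\end{abstract}

\section{Introduction}
\label{sec:intro}

The barrier of Razborov and Rudich~\cite{RR} rests on one cryptographic object, the pseudorandom function. If small circuits compute functions that look random, then no efficient test can certify that a typical function is hard. Aaronson and Drucker~\cite{AD} pointed out that arithmetic complexity lacks the corresponding object, and asked for it.

In more detail, one wants a distribution on polynomials of degree at most~$d$ over a finite field. Each of them should have an arithmetic circuit of size polynomial in $d$ and in the number of variables, and a sample should be indistinguishable from a uniformly random polynomial of degree at most~$d$. Arithmetizing a Boolean pseudorandom function does not achieve this. The result looks random on the Boolean cube, but the adversary may evaluate it elsewhere, and there nothing is guaranteed. The multilinear extension of a pseudorandom function has the opposite defect, since we do not know how to compute it efficiently.

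Aaronson and Drucker suggested determinants of random linear forms as a candidate. Forbes, Shpilka and Volk~\cite{FSV} and Grochow, Kumar, Saks and Saraf~\cite{GKSS} formulated a hitting-set version of the question, and \cite{FSV} solved it for restricted classes of tests. Chatterjee, Kumar, Ramya, Saptharishi and Tengse~\cite{CKRST} solved the hitting-set version with $VNP$ in place of $VP$, assuming that the permanent is exponentially hard. A recent paper of Narayanan~\cite{Narayanan} still describes pseudorandom polynomials with small circuits as the missing ingredient of the theory.

Cryptographers have approached the same object from other directions. Goldreich, Goldwasser and Nussboim~\cite{GGN} asked how to implement a random Boolean function so that its parity over any subcube can be queried, which amounts to evaluating a random multilinear form. Bogdanov and Wee~\cite{BW} gave a solution that must remember all previous queries. Benabbas, Gennaro and Vahlis~\cite{BGV} constructed efficiently evaluable polynomials whose coefficients look random, but only in the exponent of a group. The closest precedent for our technique is the construction of trapdoored matrices by Braverman and Newman~\cite{BN} and by Vaikuntanathan and Zamir~\cite{VZ}. These are pseudorandom forms of degree two with subquadratic circuits. From them we borrow the step of replacing a random matrix by a codeword plus noise.

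In this paper we construct pseudorandom polynomials of every degree, secure against polynomial-size adversaries with oracle access (Theorem~\ref{thm:main}). We assume the hardness of MinRank Support Learning, a decoding problem for random matrix codes~\cite{GHPT,DGNR}. In constant degree our polynomials remain secure when the whole coefficient table is revealed (Theorem~\ref{thm:abp}). We do not obtain that stronger guarantee in high degree, where the table is exponentially long.

Our argument loosely resembles Chow's observation~\cite{Chow} that natural proofs are \emph{self-defeating}. Chow assumes that no small circuit discriminates easy truth tables from random ones. He then notes that a discriminating test is itself just a Boolean function, so that the assumption can be applied again one level up, where it yields something that was not assumed. We use none of his theorems, but we make a similar change of level. Our assumption says that no small circuit discriminates certain low-rank tables from random ones. A branching program is a product of matrices of linear forms, and \emph{each factor is itself just a table}. So the assumption can be applied inside the very program that a test is trying to recognize.

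When we do this to two adjacent factors, their product turns into a product of four smaller pieces. Because variables commute, the four pieces can be regrouped in a second way, and running the assumption backwards turns them into two random factors again. The new factors are \emph{wider} than the old ones. Hence a test that distinguishes a narrow random program from a random polynomial does the same for a slightly wider program, and then for a wider one still. In the end it must distinguish a random polynomial from itself.

This handles constant degree. To reach arbitrary degree we show, with no assumption, that an adversary making $n^c$ queries cannot tell a random polynomial of high degree from a random form of \emph{constant} degree evaluated at suitably chosen easy polynomials (Theorem~\ref{thm:uncond}). The degree of the form depends on~$c$. The exponent of the circuit size does not, so one construction works for all~$c$ at once.

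\section{Preliminaries}
\label{sec:prelim}

We write $[n]=\{1,\dots,n\}$, and logarithms are to base~$2$. Fix a class of finite fields, for instance $\{\F_2\}$ or the class of all prime fields. The letter $\F$ always denotes a field in this class. Random objects are independent unless we say otherwise, and the sum of two distributions means the sum of independent samples.

Let $R_e$ be the space of homogeneous polynomials of degree~$e$ in $x_1,\dots,x_n$ over~$\F$. When such a polynomial is the input of a Boolean circuit, it is given by its coefficients. A \emph{branching program} of length~$k$ is a product of $k$ matrices with entries in~$R_1$. It computes the entries of that product, and its \emph{width} is the largest dimension of any of the matrices. We will use the standard fact that a uniform $a\times b$ matrix over~$\F$ with $b\ge a+\lambda$ has rank~$a$, except with probability at most~$2^{-\lambda}$.

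\begin{definition}
Let $X$ and $Y$ be distributions that depend on a security parameter~$\lambda$, on~$\F$, and on some integer parameters. We write $X\approx Y$ if the following holds for every constant~$C$ and all sufficiently large~$\lambda$. Whenever $\log|\F|$ and the integer parameters are at most~$\lambda^C$, no Boolean circuit of size~$\lambda^C$ distinguishes $X$ from~$Y$ with advantage~$\lambda^{-C}$.
\end{definition}

This relation is preserved by efficient randomized maps. By the usual hybrid argument, polynomially many applications of an established relation can be chained together.

\begin{assumption}
Suppose that
\begin{equation}
\label{eq:msl}
r\ge\lambda,\qquad 2r\le\min(m,m'),\qquad t\ge\lambda\,(m+m'/r).
\end{equation}
Choose uniform matrices $M_1,\dots,M_t\in\F^{m\times m'}$ and $A\in\F^{m\times r}$. For $e\in[2r]$ choose uniform $s_e\in\F^t$ and $B_e\in\F^{r\times m'}$, and put
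\[
Y_e=\sum_{l=1}^t s_{el}M_l+AB_e .
\]
Then $(M_1,\dots,M_t,Y_1,\dots,Y_{2r})\approx(M_1,\dots,M_t,U_1,\dots,U_{2r})$, where the $U_e$ are uniform in $\F^{m\times m'}$.
\end{assumption}

We call the $Y_e$ \emph{samples} and $r$ the \emph{rank}. Of course the assumption also applies to fewer than $2r$ samples.

With one sample, this is the decisional MinRank problem. The version with several errors sharing a column space was introduced, for codes that are linear over an extension field, by Gaborit, Hauteville, Phan and Tillich~\cite{GHPT}. For general matrix codes it is the MinRank Support Learning (MSL) problem of Debris-Alazard, Gaborit, Neveu and Ruatta~\cite{DGNR}. We use its decisional form, in an asymptotic range where the rank may be any small power of the dimensions.

The conditions~\eqref{eq:msl} are meant to keep clear of the attacks we know. Guessing a kernel vector succeeds with probability about $|\F|^{-r}$. The algebraic attacks of~\cite{BBC} take polynomial time when $r$ or $tr/\max(m,m')$ is bounded, whereas here both are at least~$\lambda$. Additional samples are known to be dangerous when there are about $rt/m$ of them~\cite{BB}, whereas here $rt/m\ge\lambda r$. This is evidence and not proof. In particular, we do not know how to derive the assumption from its one-sample case.

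\begin{definition}
Let $\V_n(\F)$ be the space of \emph{set-multilinear} polynomials in $n$ blocks of $n$ variables each. That is, every monomial contains exactly one variable from each block.
\end{definition}

\begin{definition}
An \emph{oracle gate} for a polynomial~$f$ over~$\F$ receives a monic $p\in\F[z]$ and a point with coordinates in $\F[z]/(p)$, and returns the value of~$f$ at that point. Suppose that for each~$n$ we have a distribution on a linear space of polynomials. The distributions are \emph{pseudorandom} if, for every~$C$ and all sufficiently large~$n$, no Boolean circuit with oracle gates and at most $n^C$ wires distinguishes a sample from a uniform element of the space with advantage~$n^{-C}$.
\end{definition}

Thus the adversary may query adaptively, and over extension fields. Each answer consists of $\deg p$ linear functionals of the coefficients of~$f$.

We close this section with two lemmas that are needed only in Section~\ref{sec:uncond}, and the reader may postpone them. The first is a form of the generic-basis argument behind algebraic shifting~\cite{Kalai}. Similar concentration statements are used in identity testing~\cite{ASS,FGS}.

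\begin{lemma}
\label{lem:shift}
Let $V_1,\dots,V_L$ be spaces of dimension at most~$m$ over a finite field~$\E$, and let $\varphi$ be a linear map on $V_1\otimes\dots\otimes V_L$ of rank at most~$2^\ell$. There is a set $\A\subseteq[m]^L$ with the following properties.
\begin{enumerate}
\item $|\A|\le2^\ell$, and $\nu_1\nu_2\cdots\nu_L\le2^\ell$ for every $\nu\in\A$.
\item Choose $u_{j,i}\in V_j$ uniformly for $j\in[L]$ and $i\in[m]$, and write $u_\nu=u_{1,\nu_1}\otimes\dots\otimes u_{L,\nu_L}$. Then the vectors $\varphi(u_\nu)$ with $\nu\in\A$ span the image of~$\varphi$, except with probability at most $L2^\ell/|\E|$.
\end{enumerate}
\end{lemma}

\begin{proof}
First let the coordinates of the $u_{j,i}$ be distinct indeterminates, and extend scalars to the field of rational functions in them. Then $u_{j,1},\dots,u_{j,m}$ span~$V_j$, so the $\varphi(u_\nu)$ span the image of~$\varphi$. Let $\A$ consist of those~$\nu$ for which $\varphi(u_\nu)$ is not in the span of the $\varphi(u_\mu)$ with $\mu$ lexicographically smaller than~$\nu$. These vectors form a basis of the image, so $|\A|\le2^\ell$.

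Suppose that $\nu\notin\A$ and $\nu_j<m$. Let $\sigma$ act on $[m]^L$ by interchanging the values $\nu_j$ and $\nu_j+1$ in coordinate~$j$. Interchanging the indeterminates of $u_{j,\nu_j}$ and $u_{j,\nu_j+1}$ is a field automorphism that carries $\varphi(u_\mu)$ to $\varphi(u_{\sigma\mu})$ for every~$\mu$. So $\varphi(u_{\sigma\nu})$ is in the span of the $\varphi(u_{\sigma\mu})$ with $\mu<\nu$.

Moreover, $\mu<\nu$ implies $\sigma\mu<\sigma\nu$. If the first difference between $\mu$ and~$\nu$ comes before coordinate~$j$, then $\sigma$ does not affect it. If it comes at~$j$, then $(\sigma\mu)_j=\mu_j<\nu_j+1$. If it comes after~$j$, then both $j$th coordinates become $\nu_j+1$. Hence $\sigma\nu\notin\A$.

It follows that $\A$ is closed under decreasing a coordinate. Each $\nu\in\A$ therefore brings with it a box of $\nu_1\cdots\nu_L$ elements of~$\A$, which proves the first property. Finally, the determinant of the vectors $\varphi(u_\nu)$, $\nu\in\A$, in a fixed basis of the image is a nonzero polynomial of degree at most $L2^\ell$. The Schwartz--Zippel lemma gives the second property.
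\end{proof}

\begin{lemma}
\label{lem:count}
Let $c\ge2$ and $\ell\ge1$ be integers, and put $L=c\ell$, $k=3c^2$ and $\beta=2^{\ell/k}$.
\begin{enumerate}
\item For each $L'\le L$, at most $2^{2\ell/c}$ sequences of $L'$ positive integers have product at most~$\beta$.
\item A sequence of $L$ positive integers with product at most~$2^\ell$ can be cut into $k$ consecutive, possibly empty, intervals so that in each interval the entries other than the last have product at most~$\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
The number of sequences in the first statement is at most
\[
\sum_{\nu}\Bigl(\frac{\beta}{\nu_1\cdots\nu_{L'}}\Bigr)^{3c}\le 2^{\ell/c}\,\zeta(3c)^{L},
\]
where $\nu$ ranges over all sequences of $L'$ positive integers. Since $\zeta(s)\le1+3\cdot2^{-s}$ for $s\ge2$, and $3c^2/8^c\le\ln2$, we have $\zeta(3c)^L\le\exp(3c\ell/8^c)\le2^{\ell/c}$.

For the second statement, scan from the left and close an interval as soon as its product exceeds~$\beta$. Since $\beta^k=2^\ell$, this happens at most $k-1$ times. The remaining entries form one more interval, and we add empty intervals if necessary.
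\end{proof}

\section{The main result}
\label{sec:main}

\begin{theorem}
\label{thm:main}
Under the MSL assumption, there is a randomized polynomial-time algorithm that, given $1^n$ and a field~$\F$ with $\log|\F|\le n$, outputs an arithmetic circuit over~$\F$ of size $n^{O(1)}$ computing a pseudorandom element of~$\V_n(\F)$.

For any $v,d<n$, the same is true with $\V_n(\F)$ replaced by the space of $v$-variate polynomials of total degree at most~$d$, or by the space of those of individual degree at most~$d$.
\end{theorem}

All of the cryptography goes into the following statement about constant degree. We prove it in this section, and deduce Theorem~\ref{thm:main} from it at the end of the next.

\begin{theorem}
\label{thm:abp}
Fix $k\ge2$, suppose that $n\ge\lambda^{2k}$, and put
\[
w_i=n\,\lambda^{4k+2i(k-i)}\qquad(0\le i\le k).
\]
Let $G_i$ be a uniform $w_{i-1}\times w_i$ matrix over~$R_1$. Under the MSL assumption, $G_1G_2\cdots G_k\approx U$, where $U$ is a uniform $w_0\times w_k$ matrix over~$R_k$.
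\end{theorem}

Note that every $w_i$ is at most $n\lambda^{5k^2}$, and that $\lambda$ may be an arbitrarily small power of~$n$. Some such lower limit on the width is needed, because Kayal, Nair and Saha~\cite{KNS} can reconstruct random programs of width up to $\sqrt n/2$.

We begin with two adjacent factors. Fix outer dimensions $P$ and~$Q$. Vectors are columns.

\begin{definition}
Let $W(J)$ be the distribution of the product of a uniform $P\times J$ matrix and a uniform $J\times Q$ matrix over~$R_1$. Equivalently, $W(J)$ is the sum of $J$ terms $GH^\tp$, with $G\in R_1^P$ and $H\in R_1^Q$ uniform.

The \emph{ring} $N(\alpha,\delta)$ is the distribution of
\[
\sum_{i,j\in[\lambda]}\ \sum_{h\in[\alpha]}\ \sum_{e\in[\delta]} a_{ih}\,v_{ej}\;b_{eh}\,u_{ij}^\tp ,
\]
where $a_{ih},v_{ej}\in R_1$, $b_{eh}\in\F^P$ and $u_{ij}\in\F^Q$ are uniform.
\end{definition}

Clearly $W(J)+W(J')=W(J+J')$. The ring has a symmetry that comes from the commutativity of the linear forms $a_{ih}$ and~$v_{ej}$. If we put $a'_{je}=v_{ej}$, $v'_{hi}=a_{ih}$, $b'_{he}=b_{eh}$ and $u'_{ji}=u_{ij}$, then the sum defining $N(\alpha,\delta)$ becomes the sum defining $N(\delta,\alpha)$ in the primed variables. Therefore
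\begin{equation}
\label{eq:symmetry}
N(\alpha,\delta)=N(\delta,\alpha).
\end{equation}
The next lemma trades a ring for an amount of width that depends on~$\delta$ but \emph{not} on~$\alpha$. Playing this against~\eqref{eq:symmetry} is the heart of the proof.

\begin{lemma}
\label{lem:exchange}
Suppose that $r\ge\lambda$, that $4r\le\min(n,P,Q)$, and that
\[
T\ge\lambda^2P/r+2rQ+6\lambda r^2n .
\]
Under the MSL assumption, for all $\alpha,\delta\in\{r,2r\}$,
\[
W(\lambda\delta+T)\approx N(\alpha,\delta)+W(T).
\]
\end{lemma}

\begin{proof}
Put $t=\lambda(\lambda n+\lceil P/r\rceil)$ and $t'=\lambda\delta n+Q$. Since $\lambda\le r$ and $\delta\le2r$,
\[
\lambda t+\delta t'\le\lambda^3n+\lambda^2P/r+\lambda^2+4\lambda r^2n+2rQ\le T .
\]
We may add an independent sample of $W(T-\lambda t-\delta t')$ to both sides, so it suffices to treat the case $T=\lambda t+\delta t'$. Write a sample of $W(\lambda\delta+T)$ as
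\begin{equation}
\label{eq:three}
\sum_{i\in[\lambda],\,e\in[\delta]}G_{ie}H_{ie}^\tp
+\sum_{l\in[t],\,i\in[\lambda]}M_{li}Z_{li}^\tp
+\sum_{l\in[t'],\,e\in[\delta]}Z'_{le}(M'_{le})^\tp ,
\end{equation}
where the vectors $G_{ie},M_{li},Z'_{le}\in R_1^P$ and $H_{ie},Z_{li},M'_{le}\in R_1^Q$ are uniform.

A list of $\lambda$ vectors in~$R_1^P$ is the same thing as a matrix in $\F^{\lambda n\times P}$, whose rows are indexed by a position in the list and a variable. So $(M_{li})_{i}$ is such a matrix for each~$l$, and $(G_{ie})_{i}$ is such a matrix for each~$e$. Apply the MSL assumption with $m=\lambda n$, $m'=P$, rank~$\alpha$, and $t$ public matrices $(M_{li})_i$. The conditions~\eqref{eq:msl} hold, and we need only $\delta\le2\alpha$ samples. The expression~\eqref{eq:three} can be sampled efficiently given the $M_{li}$ and the~$G_{ie}$. Hence, up to~$\approx$, we may replace $G_{ie}$ by
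\[
\sum_{l}s_{el}M_{li}+\widehat G_{ie},
\qquad\text{where}\quad \widehat G_{ie}=\sum_{h\in[\alpha]}a_{ih}b_{eh}.
\]
Here the linear forms $a_{ih}$ make up the matrix~$A$ of the assumption, and the vectors $b_{eh}$ are the rows of~$B_e$.

Similarly, $(M'_{le})_e$ and $(H_{ie})_e$ are matrices in $\F^{\delta n\times Q}$. Apply the assumption again, with $m=\delta n$, $m'=Q$, rank~$\lambda$, $t'$ public matrices, and $\lambda$ samples indexed by~$i$. The conditions~\eqref{eq:msl} hold because $t'=\lambda(m+m'/\lambda)$. So we may also replace $H_{ie}$ by
\[
\widetilde H_{ie}=\sum_l s'_{il}M'_{le}+\widehat H_{ie},
\qquad\text{where}\quad \widehat H_{ie}=\sum_{j\in[\lambda]}v_{ej}u_{ij}.
\]
After both replacements, \eqref{eq:three} equals
\[
\sum_{i,e}\widehat G_{ie}\widehat H_{ie}^\tp
+\sum_{l,i}M_{li}\Bigl(Z_{li}+\sum_e s_{el}\widetilde H_{ie}\Bigr)^\tp
+\sum_{l,e}\Bigl(Z'_{le}+\sum_i s'_{il}\widehat G_{ie}\Bigr)(M'_{le})^\tp .
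\]
The first sum is the ring $N(\alpha,\delta)$. The vectors added to $Z_{li}$ and $Z'_{le}$ do not depend on any $Z$ or~$Z'$. The vectors in large parentheses are therefore jointly uniform, and independent of all the $M,M',a,b,u,v$. So the last two sums form a sample of $W(T)$ that is independent of the ring.
\end{proof}

\begin{lemma}
\label{lem:two}
Suppose that $r\ge\lambda$, that $4r\le\min(n,P,Q)$, and that
\begin{equation}
\label{eq:threshold}
J\ge\lambda^2P/r+2rQ+7\lambda r^2n .
\end{equation}
Under the MSL assumption, $W(J)\approx U$, where $U$ is a uniform $P\times Q$ matrix over~$R_2$. The same holds if $P$ and~$Q$ are interchanged in~\eqref{eq:threshold}.
\end{lemma}

\begin{proof}
The number $T=J-\lambda r$ satisfies the hypothesis of Lemma~\ref{lem:exchange}. Using that lemma, then~\eqref{eq:symmetry}, then the lemma again, we get
\[
W(J)\approx N(2r,r)+W(T)=N(r,2r)+W(T)\approx W(2\lambda r+T)=W(J+\lambda r).
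\]
The new width again satisfies~\eqref{eq:threshold}, so we may repeat the step. After polynomially many repetitions the width is at least $Qn+\lambda$. At that point the rows of the right factor span $R_1^Q$ over~$\F$, except with probability~$2^{-\lambda}$. When they do, each row of the product is the image of a uniform vector under a linear map onto~$R_2^Q$, so the product is uniform. The last sentence of the lemma follows by transposition.
\end{proof}

Roughly speaking, Lemma~\ref{lem:two} says that an inner width may be increased unnoticed once it is comfortably larger than the geometric mean of its two neighbors. The widths in Theorem~\ref{thm:abp} were chosen to have this property everywhere.

\begin{proof}[Proof of Theorem~\ref{thm:abp}]
We modify the program in rounds $\tau=0,1,2,\dots$. In each round we double the inner widths $1,\dots,k-1$, one at a time, keeping all matrices uniform and leaving $w_0$ and~$w_k$ fixed. We claim that each doubling changes the product only up to~$\approx$.

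Consider the doubling of the $i$th width in round~$\tau$. Let $J$ be either its old value $2^\tau w_i$ or its new value $2^{\tau+1}w_i$, and put $\sigma=|k-2i|\le k-2$. The numbers $w_{i-1}$ and $w_{i+1}$ are $w_i\lambda^{2\sigma-2}$ and $w_i\lambda^{-2\sigma-2}$ in some order, and each has been multiplied by at most $2^{\tau+1}$. So the two current neighboring widths can be named $P$ and~$Q$ in such a way that
\[
P\le2J\lambda^{2\sigma-2},\qquad Q\le2J\lambda^{-2\sigma-2}.
\]
Take $r=\lambda^{2\sigma+1}$. Then $r\ge\lambda$ and $4r\le\lambda^{2k}\le n\le\min(P,Q)$. Since $J\ge n\lambda^{4k}$ and $4\sigma+3\le4k-5$,
\[
\lambda^2P/r+2rQ+7\lambda r^2n\le\frac{2J}{\lambda}+\frac{4J}{\lambda}+\frac{7J}{\lambda}\le J
\]
for $\lambda\ge13$. By Lemma~\ref{lem:two}, the product $G_iG_{i+1}$ is indistinguishable from uniform both before and after the doubling. Given this product, we can sample the other factors and compute all coefficients of the full product in polynomial time, because $k$ is fixed. This proves the claim.

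Stop as soon as every inner width has been multiplied by at least $n^k+1$. The widths are still polynomially bounded, and each inner width is now at least $w_0n^k+\lambda$. Suppose that $G_1\cdots G_i$ is uniform over~$R_i$ for some $i<k$, as it is for $i=1$. Its columns then span $R_i^{w_0}$, except with probability~$2^{-\lambda}$. When they do, multiplying by the uniform matrix $G_{i+1}$ gives a uniform matrix over~$R_{i+1}$. By induction, the final product is within statistical distance $k2^{-\lambda}$ of~$U$.
\end{proof}

\section{An unconditional result}
\label{sec:uncond}

Theorem~\ref{thm:abp} compresses tables with a constant number of indices. We now show that such tables are all that a query-limited adversary can see. No hardness assumption is involved.

\begin{definition}
A \emph{$(k,K)$-frame} over a field~$\E$ is an array $h=(h_{s,i})_{s\in[k],\,i\in[K]}$ of polynomials such that every product $h_{1,i_1}\cdots h_{k,i_k}$ lies in $\V_n(\E)$. For a table $g\in\E^{[K]^k}$ we write
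\[
g(h)=\sum_{i_1,\dots,i_k}g(i_1,\dots,i_k)\,h_{1,i_1}\cdots h_{k,i_k}.
\]
\end{definition}

\begin{theorem}
\label{thm:uncond}
Let $c\ge2$ be an integer, and put $\ell=\lceil c\log n\rceil$, $L=c\ell$, $k=3c^2$ and $K=2n^4$. Suppose that $(L+1)^k\le n$, and let $\E$ be a finite field with $|\E|\ge2^n$. One can sample arithmetic circuits for a list~$\Gamma$ of at most $2n^4$ $(k,K)$-frames, using $n^{O(1)}$ operations with an exponent independent of~$c$, so that the following holds. If the tables $g_h$ are uniform, then no algorithm that adaptively queries at most $n^c$ linear functionals distinguishes
\[
f=\sum_{h\in\Gamma}g_h(h)
\]
from a uniform element of $\V_n(\E)$ with advantage greater than $\eta=8n^{c+4}2^{-n}$.
\end{theorem}

\begin{proof}
The frames are sampled in four steps.
\begin{enumerate}
\item For each block $t\in[n]$, choose uniform linear forms $y_{t,1},\dots,y_{t,n}$ in the variables of that block.
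\item Choose $2n^3$ uniform functions $\pi:[n]\to[L]$.
\item For each $\pi$ and each $j\in[L]$, let $Y_{\pi,j}$ be the span of the products $\prod_{t\in\pi^{-1}(j)}y_{t,\nu_t}$ in which at most one $\nu_t$ differs from~$1$. An empty product is~$1$. There are at most $n^2$ such products. Choose uniform elements $u_{\pi,j,i}\in Y_{\pi,j}$ for $i\in[n^2]$.
\item For each $\pi$, and each way of cutting $[L]$ into consecutive, possibly empty, intervals $I_1,\dots,I_k$, form one frame. Its $s$th row lists the products $\prod_{j\in I_s}u_{\pi,j,\nu_j}$, with $\nu_j\in[n^2]$, in which the indices $\nu_j$ other than the last have product at most $\beta=2^{\ell/k}$.
\end{enumerate}
By Lemma~\ref{lem:count}, a row has at most $n^2\cdot2^{2\ell/c}\le2n^4=K$ entries, and we pad it with zeros. A product of one entry from each row is linear in every block, so these arrays are frames. There are at most $(L+1)^k\le n$ ways of cutting, and hence at most $2n^4$ frames. The bound on the number of operations is now clear.

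Let $V_\Gamma$ be the span of all the products $h_{1,i_1}\cdots h_{k,i_k}$ with $h\in\Gamma$. For fixed~$\Gamma$, the polynomial $f$ is uniform on~$V_\Gamma$. We claim that for every fixed linear map~$\varphi$ on $\V_n(\E)$ of rank at most~$2^\ell$,
\begin{equation}
\label{eq:onto}
\Pr\bigl[\varphi(V_\Gamma)=\varphi(\V_n(\E))\bigr]\ge1-\eta .
\end{equation}

The space $\V_n(\E)$ is the tensor product of the $n$ spaces of linear forms in the separate blocks. Let $\A$ be the set that Lemma~\ref{lem:shift} provides for~$\varphi$, and write $y_\nu=\prod_t y_{t,\nu_t}$. Except with probability $n2^\ell/|\E|$, the vectors $\varphi(y_\nu)$ with $\nu\in\A$ span the image of~$\varphi$.

Each $\nu\in\A$ has product at most~$2^\ell$, so at most $\ell$ of its coordinates differ from~$1$. A uniform~$\pi$ is injective on those coordinates with probability at least
\[
(1-1/c)^\ell\ge4^{-\ell/c}\ge1/(2n^2).
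\]
Thus, except with probability $2^\ell e^{-n}$, every $\nu\in\A$ has such a~$\pi$ among those chosen. In that case $y_\nu$ lies in the space~$Y_\pi$ spanned by the products of one element from each of $Y_{\pi,1},\dots,Y_{\pi,L}$. So the spaces $\varphi(Y_\pi)$ together span the image of~$\varphi$.

Now fix the outcome of the first two steps. For each~$\pi$, apply Lemma~\ref{lem:shift} to the spaces $Y_{\pi,1},\dots,Y_{\pi,L}$ and to the composition of multiplication with~$\varphi$. Except with total probability $2n^3L2^\ell/|\E|$, every $\varphi(Y_\pi)$ is spanned by the images of products $\prod_j u_{\pi,j,\nu_j}$ with $\nu_1\cdots\nu_L\le2^\ell$. By the second part of Lemma~\ref{lem:count}, each such product is a product of one entry from each row of some frame, and so it lies in~$V_\Gamma$. Since $L\le n$ and $2^\ell\le2n^c$, the three failure probabilities add up to at most~$\eta$. This proves~\eqref{eq:onto}.

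It remains to deal with adaptivity, which we do by the standard comparison of transcripts~\cite{Patarin}. We may assume that the algorithm is deterministic. Fix a transcript that can occur when the oracle is uniform, and let $\varphi$ be the list of functionals queried in it. Its rank is at most $n^c\le2^\ell$. The algorithm produces this transcript exactly when $\varphi$ takes the recorded value on the oracle. For a uniform oracle this has probability $1/|\varphi(\V_n(\E))|$. For the oracle~$f$ it has the same probability whenever $\Gamma$ satisfies the event in~\eqref{eq:onto}. So every transcript is at least $1-\eta$ times as likely under~$f$ as under a uniform oracle, and the two distributions of transcripts are within distance~$\eta$.
\end{proof}

We can now put the two halves together.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\E$ be the extension of~$\F$ of degree $D=\lceil n/\log|\F|\rceil\le n$. Fix a basis $\omega_1,\dots,\omega_D$ of $\E$ over~$\F$, and let $\theta:\E\to\F$ be the first coordinate. Call an integer $c\ge2$ \emph{admissible} if, in the notation of Theorem~\ref{thm:uncond}, $(L+1)^k\le n$ and $13^{5k^2}\le n$. At most $\log n$ integers are admissible, and each fixed~$c$ is admissible for all large~$n$.

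For admissible~$c$, we generate a table in $\F^{[K]^k}$ as follows. Put $\lambda=\lceil n^{1/(5k^2)}\rceil$, so that $\lambda^{5k^2}\le2^{5k^2}n\le n^2$. Take the program of Theorem~\ref{thm:abp} in the $kK$ variables $z_{s,i}$, where $s\in[k]$ and $i\in[K]$. The theorem applies because $kK\ge\lambda^{2k}$, and the width~$w$ of the program is at most $kKn^2$. Our table consists of the coefficients of the monomials $z_{1,i_1}\cdots z_{k,i_k}$ in the $(1,1)$ entry of the product. For fixed~$c$, Theorem~\ref{thm:abp} shows that this table is indistinguishable from a uniform one.

The polynomial with this coefficient table has a small circuit. Let $G_j^{(s)}$ be the part of~$G_j$ that involves $z_{s,1},\dots,z_{s,K}$. Define row vectors $p_S$ for $S\subseteq[k]$ by
\[
p_\emptyset=(1,0,\dots,0),\qquad p_S=\sum_{s\in S}p_{S\setminus\{s\}}\,G^{(s)}_{|S|}.
\]
The polynomial is the first entry of~$p_{[k]}$. Computing it takes $O(2^kkw^2K)=n^{O(1)}$ operations, with an exponent independent of~$c$.

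For each admissible~$c$, sample a list~$\Gamma$ as in Theorem~\ref{thm:uncond}. For each $h\in\Gamma$ put $g_h=\sum_\rho\omega_\rho\,g_{h,\rho}$, where the $g_{h,\rho}$ are independent tables generated as above. Let $f_c=\sum_{h\in\Gamma}g_h(h)$, and output
\[
f=\theta\Bigl(\sum_{c\text{ admissible}}f_c\Bigr),
\]
where $\theta$ is applied to every coefficient. Substituting the frames for the variables $z_{s,i}$ gives a circuit of size $n^{O(1)}$ over~$\E$ for the sum. Representing each intermediate polynomial by its $D$ coordinates gives a circuit of size $n^{O(1)}$ over~$\F$ for~$f$. The whole construction takes polynomial time, up to a negligible error in sampling field elements.

Now consider an adversary with at most $n^c$ wires, where $c\ge2$ is a fixed integer and $n$ is large. The summand $f_c$ uses at most $2n^5$ tables $g_{h,\rho}$, each with $K^k=n^{O_c(1)}$ entries. Given these tables explicitly, we can sample everything else and answer the oracle queries in time $n^{O_c(1)}$, which is polynomial in~$\lambda$. So we may replace the tables by uniform ones, one at a time, changing the acceptance probability by only $n^{-\omega(1)}$. The tables $g_h$ belonging to $f_c$ are then uniform over~$\E$.

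The adversary learns at most $n^c$ linear functionals of~$f$ over~$\F$. Each of them can be computed by applying the same functional, extended to~$\E$, to the sum of the summands and then applying~$\theta$. Fix all the summands other than~$f_c$. By Theorem~\ref{thm:uncond}, we may replace $f_c$ by a uniform element of $\V_n(\E)$ at a further cost of~$\eta$. But then $f$ is uniform in $\V_n(\F)$. Since $c$ was arbitrary, $f$ is pseudorandom.

For total degree at most~$d$, substitute $(1,x_1,\dots,x_v,0,\dots,0)$ for each of the first $d$ blocks. For individual degree at most~$d$, substitute $(1,x_t,\dots,x_t^d,0,\dots,0)$ for the $t$th block, for each $t\le v$. In both cases substitute $(1,0,\dots,0)$ for the remaining blocks. Each substitution is a linear map from $\V_n(\F)$ onto the required space, so it carries the uniform distribution to the uniform distribution. It preserves polynomial circuit size, and a query to the new polynomial is a query to~$f$.
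\end{proof}

\section{Three consequences}
\label{sec:consequences}

Throughout this section we make the MSL assumption. The first consequence is a barrier in the original sense of Razborov and Rudich. The property may be any efficient Boolean test, and need not be given by an algebraic equation.

\begin{corollary}
\label{cor:natural}
Fix $k\ge2$, $\epsilon>0$ and~$C$, and suppose that $\log|\F|\le n^C$. For all sufficiently large~$n$, there is no subset of~$R_k$ that has density at least~$n^{-C}$, is decided by a Boolean circuit of size~$n^C$, and contains no polynomial computed by a branching program of length~$k$ and width at most~$n^{1+\epsilon}$.
\end{corollary}

\begin{proof}
We may assume that $\epsilon\le1$. Apply Theorem~\ref{thm:abp} with $\lambda=\lfloor n^{\epsilon/(5k^2)}\rfloor$. Such a subset would never contain the $(1,1)$ entry of the product, but would contain the $(1,1)$ entry of~$U$ with probability at least~$n^{-C}$.
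\end{proof}

Programs of this width have circuits of size $O(n^{3+2\epsilon})$. So natural proofs cannot establish circuit lower bounds much beyond~$n^3$ in any constant degree~$k$, although most forms of degree~$k$ require size $n^{k-o(1)}$.

The second consequence concerns learning. Here it matters that the learner may query points outside the Boolean cube, for otherwise ordinary pseudorandom functions would suffice.

\begin{corollary}
There is no randomized algorithm that, given $s$ and oracle access to a multilinear polynomial in $v$ variables over~$\F$ with an arithmetic circuit of size~$s$, runs in time polynomial in $s$, $v$ and $\log|\F|$ and outputs, with probability at least $2/3$, a Boolean circuit computing the polynomial on $\{0,1\}^v$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} with $v=n-1$ and individual degree~$1$. Run the algorithm, and compare its output with the oracle at a uniform point of $\{0,1\}^v$. On a pseudorandom polynomial they agree with probability at least~$2/3$.

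The evaluations of a multilinear polynomial at the $2^v$ points of the cube are linearly independent functionals, so only polynomially many of them lie in the span of the functionals already queried. For a uniform oracle, the value at any other point is uniform given the transcript. The probability of agreement is then at most $1/2+o(1)$, which contradicts pseudorandomness.
\end{proof}

The third consequence removes the state from the implementation of Bogdanov and Wee~\cite{BW}, at the price of a computational assumption.

\begin{corollary}
Suppose that the MSL assumption holds for~$\F_2$. One can sample, in polynomial time, a polynomial-size key that determines a function $F:\{0,1\}^n\to\{0,1\}$ and from which the parity of~$F$ over any subcube can be computed in polynomial time. No polynomial-size adversary making such parity queries distinguishes $F$ from a uniformly random function.
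\end{corollary}

\begin{proof}
The key is the circuit of Theorem~\ref{thm:main}, with all but the first two variables of each block set to zero. Let $F$ be the coefficient table of the resulting polynomial. A subcube fixes each coordinate to~$0$, fixes it to~$1$, or leaves it free. Give the corresponding block the value $(1,0)$, $(0,1)$ or $(1,1)$ respectively. The value of the polynomial at this point is the parity of~$F$ over the subcube. A uniform element of $\V_n(\F_2)$ gives a uniform~$F$ in the same way.
\end{proof}

\section{Final remarks}

One would like to assume only the hardness of MinRank with a single sample. The obstacle lies in the first replacement in Lemma~\ref{lem:exchange}. The widths of our program rise toward the middle, so Lemma~\ref{lem:two} must allow $J$ to be smaller than the neighboring width~$P$. We achieve this by letting many samples share one column space, and we do not know how to do without that sharing. We also do not know whether a random oracle alone suffices to implement subcube parities without state, which is the information-theoretic form of the question in~\cite{GGN}.

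Our security guarantee in high degree is against polynomial-size adversaries. A natural property of polynomials of degree~$n$ may run in exponential time, so Theorem~\ref{thm:main} does not rule out natural proofs in that range, and Corollary~\ref{cor:natural} is confined to constant degree. The limit of the present method is visible in the factor $\lambda^{2i(k-i)}$ in Theorem~\ref{thm:abp}. Each inner width has to exceed the geometric mean of its neighbors by a power of~$\lambda$, and these factors accumulate along the program. If the loss could be made additive, then random branching programs of polynomial length and width would become a plausible target for the same argument. Whether this is possible we leave open.

\end{document}
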